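# Which right-angled Artin groups contain surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, by forbidden induced subgraphs, the finite graphs $K$ whose right-angled Artin group $A(K)$ contains the fundamental group of a closed hyperbolic surface. The condition can be tested in polynomial time. When it fails, every finitely generated subgroup of $A(K)$ is free or contains $\mathbb Z^2$. This solves the main problem of Crisp, Sageev and Sapir and three further problems of theirs, answers a question of Sapir, and proves a conjecture of Kim.

## 1. Introduction

Graphs are finite and simple. The group $A(K)$ is generated by the vertices of $K$, with adjacent vertices commuting. A *surface group* is the fundamental group of a closed surface of negative Euler characteristic. A *long hole* is an induced cycle of length at least 5, and a *long antihole* is the complement of one. The antihole of length 6 is the *prism*.

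### Previous results

Servatius, Droms and Servatius [SDS] proved that $A(K)$ contains a surface group if $K$ has a long hole. Gordon, Long and Reid [GLR] asked about the converse. Kim [K1] showed that long antiholes also give surface groups.

Crisp, Sageev and Sapir [CSS] posed the classification problem. They found eight forbidden graphs, including the prism, and settled the case of at most eight vertices by computer. Chordal and chordal bipartite graphs give no surface groups [CSS, K2]. Kim [K2] found further forbidden graphs and conjectured that having no surface subgroup is preserved by gluing graphs along cliques. Sapir [Sa, §7] asked whether the problem is decidable. Koberda [Ko] noted in July 2026 that no complete characterization seemed to be known.

### Notation

We identify sets of vertices with induced subgraphs. We write $N(U)$ for the set of vertices outside $U$ with a neighbour in $U$, and $N[U]=U\cup N(U)$. A vertex is *complete* to $U$ if it is adjacent to all of $U$, and $U^\perp$ is the set of such vertices. Two sets are *anticomplete* if they are disjoint and no edge joins them.

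A set $E$ *covers* $U$ if $U\subseteq N(E)$. A set $X$ *splits* $U$ if $\emptyset\ne X\cap U\ne U$.

The *co-components* of $U$ are the components of its complement graph. Thus $A(U)$ is the direct product of the groups of the co-components. A set with exactly one co-component is *co-connected*. An *antipath* is a path in the complement graph.

### Results

**Definition.** A pair of vertex sets $(X,X')$ is a *step* if $X\cup X'$ has co-components $P\subseteq X$ and $Q\subseteq X'$ such that $X'$ splits $P$ and $X$ splits $Q$.

A *staircase* of length $m\ge1$ in $K$ is a sequence $s,X_0,\dots,X_m,t$, where $s,t$ are vertices and the $X_i$ are vertex sets, such that:

1. $s$ is complete to $X_0$, and $t$ is complete to $X_m$;
2. each $(X_{i-1},X_i)$ is a step;
3. for $0\le i\le m$, the sets
$$V_i^-=\{s\}\cup X_0\cup\dots\cup X_i,\qquad V_i^+=X_i\cup\dots\cup X_m\cup\{t\}$$
have $V_i^-\setminus X_i$ anticomplete to $V_i^+\setminus X_i$.

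We write $P_i,Q_i$ for co-components witnessing the $i$th step. They are distinct, and neither is a clique. The definition is symmetric under reversal and involves only the subgraph induced on the listed vertices.

**Theorem A.** *The following are equivalent.*

1. *$A(K)$ contains a surface group.*
2. *$A(K)$ has a finitely generated subgroup that is not free and does not contain $\mathbb Z^2$.*
3. *$K$ contains a long hole, an induced prism, or a staircase.*

This solves Problem 1.1 of [CSS]. It also shows that if $A(K)$ has no surface subgroup, then all its hyperbolic subgroups are free, which answers their Problem 1.9.

**Theorem B.** *There is a polynomial-time algorithm that decides whether $A(K)$ contains a surface group.*

Call $K$ *surface-free* if $A(K)$ contains no surface group. The next corollary answers Problems 1.6 and 1.7 of [CSS]. Its first part is Kim's conjecture.

**Corollary C.** *(a) A graph obtained by gluing two surface-free graphs along a clique is surface-free.*

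*(b) If distinct vertices $a,a'$ have the same neighbours outside $\{a,a'\}$ and $K-a'$ is surface-free, then $K$ is surface-free.*

For $n\ge4$, let $Z_n$ have vertices $s,c_1,\dots,c_n,t$. Join $c_i$ to $c_j$ when $|i-j|\in\{1,3\}$, join $s$ to $c_1,c_2,c_3$, and join $t$ to $c_{n-2},c_{n-1},c_n$. This is a staircase with $X_i=\{c_{i+1},c_{i+2},c_{i+3}\}$. The graphs $Z_4$ and $Z_5$ are $P_2(6)$ and $P_1(7)$ of [CSS].

**Corollary D.** *The graph $Z_n$ is not surface-free, but all its proper induced subgraphs are. Hence no finite list of forbidden induced subgraphs characterizes surface-free graphs.*

The proofs use no computation. Doubling a surface by means of a generator, and exploiting commutators in direct products, are ideas from [CSS, K2].

We use standard facts about the Salvetti complex $\mathcal S(K)$; see [Ch]. Its universal cover is a CAT(0) cube complex with vertex set $A(K)$. Reduced words label geodesic edge paths, and each coset of $A(U)$ is convex. Hyperplanes are labelled by vertices of $K$ and can cross only if their labels are adjacent. The hyperplane dual to the edge from $x$ to $xv^{\pm1}$ has stabilizer $xA(N(v))x^{-1}$.

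## 2. Three lemmas on graphs

A *detour* consists of vertices $z,z'$, possibly equal, and an induced path with at least two interior vertices, such that the ends of the path are its only vertices complete to $\{z,z'\}$.

**Lemma 2.1.** *(a) A graph with a detour contains a long hole, an induced prism, or a staircase.*

*(b) A graph with no detour has no long hole, no long antihole, no induced antipath on six vertices, and no staircase of length 1.*

*Proof.* (a) Let the path be $p_0\dots p_{r+1}$, with $r\geq 2$. Neither $z$ nor $z'$ lies on it. If one of them has two consecutive non-neighbours on the path, there is a long hole. Otherwise the interior vertices are adjacent alternately to $z'$ only and to $z$ only, say starting with $z'$.

If $z,z'$ are adjacent, then
$$p_0,\ \{z,z',p_1\},\dots,\{z,z',p_r\},\ p_{r+1}$$
is a staircase. If they are not adjacent, we have a prism when $r=2$ and the hole $z'p_0zp_2p_3$ when $r\ge3$.

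(b) A long hole gives a detour with $z=z'$. An induced antipath or antihole $v_1,\dots,v_6$ gives the detour $v_4v_2v_5v_3$ with $z=v_1$ and $z'=v_6$. An antihole of length 5 is a hole, and one of length at least 7 contains an induced antipath on six vertices.

In a staircase of length 1, choose non-adjacent $z\in P_1\cap X_1$ and $p\in P_1\setminus X_1$. Also choose non-adjacent $z'\in Q_1\cap X_0$ and $q\in Q_1\setminus X_0$. Then the path $spqt$ gives a detour. ∎

Case (ii) of the next lemma is due to Hayward [Ha]. Case (i) is related to the argument of Chudnovsky and Seymour in [CSS, §9].

**Lemma 2.2.** *Suppose $K$ has no detour. Let $W$ be co-connected, and let $E$ be a connected set covering $W$. Assume that either*

*(i) no vertex of $E$ is complete to $W^\perp$, or*

*(ii) $W$ is covered by a connected set $T$ anticomplete to $E$.*

*Then some vertex of $E$ is complete to $W$.*

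*Proof.* In either case, take a counterexample in which the sets have least total size. Then $|W|\ge2$. Choose distinct $u,v\in W$ with $W-u$ and $W-v$ co-connected. By minimality, $E$ contains a vertex $p$ complete to $W-v$ and a vertex $q$ complete to $W-u$.

Again by minimality, $E$ is an induced path from $p$ to $q$, and neither $E-p$ nor $E-q$ covers $W$. So $p$ is the only neighbour of $u$ in $E$, and $q$ is the only neighbour of $v$ in $E$. Let $v,\dots,u$ be a shortest antipath in $W$.

(i) Suppose $u,v$ are non-adjacent, so that $u,E,v$ is an induced path. Choose $z,z'\in W^\perp$ non-adjacent to its first and second interior vertices respectively. The segment from $u$ to the next vertex complete to $\{z,z'\}$ gives a detour.

So $u,v$ are adjacent. Since there is no long hole, $E=\{p,q\}$. Then $p,v,\dots,u,q$ is an induced antipath on at least five vertices. Adding a vertex of $W^\perp$ non-adjacent to $p$ contradicts Lemma 2.1(b).

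(ii) If $T$ meets $W^\perp$, then (i) applies. Otherwise $T$ has the same form as $E$, with ends $p',q'$. If $u,v$ are non-adjacent, then $E\cup T\cup\{u,v\}$ is a long hole. If they are adjacent, then $p,v,\dots,u,q'$ is a long antihole. ∎

We will assemble staircases from two halves. A *marked set* is a pair $(D,L)$ with $D$ connected and $L\subseteq N(D)$. Two marked sets $(D,L)$ and $(D',L')$ are *in step* if $N(D)\cup N(D')$ has co-components $P,Q$ with
$$P\subseteq L,\quad P\cap L'\neq\emptyset,\quad P\not\subseteq N(D'),$$
$$Q\subseteq L',\quad Q\cap L\ne\emptyset,\quad Q\not\subseteq N(D).$$
In that case $(X,X')$ is a step whenever $L\subseteq X\subseteq N(D)$ and $L'\subseteq X'\subseteq N(D')$.

A *cap of length $r\ge0$* for $(D,L)$ is a sequence of marked sets
$$(D,L)=(D_0,L_0),\dots,(D_r,L_r),\qquad D_0\supseteq\dots\supseteq D_r,$$
with consecutive terms in step, together with a vertex of $D_r$ complete to $L_r$, called its *tip*.

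A staircase is *tight* if, for $0<i<m$, no component of $K\setminus X_i$ meets both $V_i^-$ and $V_i^+$.

**Lemma 2.3.** *The graph $K$ has a tight staircase in each of the following cases.*

*(a) $D,D'$ are anticomplete, and $(D,L),(D',L')$ are in step and have caps.*

*(b) $(D,L)$ has a cap of positive length, and some $z\notin N[D]$ is complete to $L$.*

*(c) $D,D'$ are anticomplete, $N(D)=N(D')$, and $(D,L),(D',L')$ have caps of positive length.*

*Proof.* In (a), take the list
$$N(D'_{r'}),\dots,N(D'_0),N(D_0),\dots,N(D_r),$$
with the tips as $s$ and $t$. In (c), do the same but list $N(D'_0)=N(D_0)$ only once. In (b), take $N(D_0),\dots,N(D_r)$, with $s=z$ and with the tip as $t$.

Intersect the first term with $N(s)$ and the last with $N(t)$. These terms still contain their marked subsets, so consecutive terms form steps. Among the listed vertices, the neighbours of $s$ now form exactly the first term, and the neighbours of $t$ form exactly the last.

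Every other term is $N(E)$ for a set $E$ in one of the caps. Everything listed on one side of this term lies in $N[E]$, and everything on the other side avoids $E$. This gives condition 3 and tightness. ∎

## 3. Staircases give surface groups

**Lemma 3.1.** *Let $U_1,\dots,U_n$ be nonempty proper subsets of a co-connected graph $W$. Then suitable conjugates of the groups $A(U_j)$ in $A(W)$ generate their free product.*

*Proof.* Fix $z\in W$. Given a nonempty proper subset $U$, choose a walk $v_1,\dots,v_l=z$ in the complement graph that starts outside $U$ and visits every vertex. For either sign, the path from $1$ labelled $v_1\cdots v_{l-1}z^{\pm1}$ is geodesic. It enters nested half-spaces $\mathfrak h_1\supset\dots\supset\mathfrak h_l=\mathfrak h$, and $\mathfrak h_1$ misses $A(U)$.

Let $1\ne a\in A(U)$, and let $\kappa$ be a hyperplane separating $1$ from $a$. It is dual to an edge in $A(U)$. It cannot cross the boundary of an $\mathfrak h_i$ with the same label, so it misses $\mathfrak h$. Thus $\mathfrak h$ lies on the same side of $\kappa$ as $1$. Likewise $a\mathfrak h$ lies on the same side as $a$. Hence $a\mathfrak h\cap\mathfrak h=\emptyset$.

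Up to translation there are just two half-spaces labelled $z$, and the two signs give both. So each has infinitely many pairwise disjoint translates.

Let $\mathfrak h(U_j)$ be the half-space constructed for $U_j$ with the positive sign. We can choose $g_j$ so that the complements $\Omega_j$ of the half-spaces $g_j\mathfrak h(U_j)$ are pairwise disjoint. Every nontrivial element of $g_jA(U_j)g_j^{-1}$ maps the complement of $\Omega_j$ into $\Omega_j$. The ping-pong lemma applies. ∎

A *block* is a compact connected non-orientable surface of Euler characteristic $-8$ with four parametrized boundary circles. Two circles are called left and two right, and each carries a marked point. Any two blocks are homeomorphic by a map preserving these data, because every self-homeomorphism of the boundary of a connected non-orientable surface extends over the surface.

We consider maps from a block to a Salvetti complex that send marked points to the vertex. A path between marked points then reads a group element. Such a map is *right $U$-acylindrical* if every path between right marked points that reads an element of $A(U)$ is homotopic, relative to its ends, into the boundary. We define *left $U$-acylindrical* in the same way.

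**Lemma 3.2.** *Let $W$ be co-connected. For $j=1,2$, let $U_j\subsetneq W$ and $1\ne\xi_j\in A(U_j)$. There is an element $1\ne u\in A(W)$ with the following property. For each $j$, some right $U_j$-acylindrical map from a block to $\mathcal S(W)$ reads $u$ on both left circles and $\xi_j$ on both right circles.*

*Proof.* Let $S_0$ be the non-orientable surface with one boundary circle, with fundamental group $F=F(a_1,b_1,a_2,b_2,c)$ and boundary word
$$\partial=[a_1,b_1][a_2,b_2]c^2.$$
Apply Lemma 3.1 to $U_1,U_2$ and three singletons. Sending the five generators to nontrivial elements of the five free factors, we obtain an embedding $\psi:F\to A(W)$ with
$$\psi(a_j)=g_j\xi_jg_j^{-1},\qquad \psi^{-1}\big(g_jA(U_j)g_j^{-1}\big)=\langle a_j\rangle .$$
Put $u=\psi(\partial)$. We treat $j=1$; the other case is the same with the indices exchanged.

Take the double cover of $S_0$ in which $b_2$ is the only generator with nontrivial monodromy. Both the boundary and the two-sided simple curve $a_1$ have two lifts. Cut along just one lift $\alpha$ of $a_1$, and call the result $\Sigma$. It is connected, since a lift of $b_1$ crosses $\alpha$ once. It is non-orientable, since a lift of $c$ is one-sided and misses $\alpha$. So $\Sigma$ is a block, with the lifts of $\partial$ on the left and the two copies of $\alpha$ on the right.

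Base $S_0$ on the curve $a_1$, and realize $g_1^{-1}\psi g_1$ by a based map $S_0\to\mathcal S(W)$. Mark the right circles of $\Sigma$ over the base point. They read $\xi_1$. After a homotopy in their collars, the left circles read $u$.

Suppose a path $\gamma$ between right marked points reads an element of $A(U_1)$. It projects to a power of $a_1$, so in the double cover it is homotopic to a power of $\alpha$. Its mod 2 intersection number with $\alpha$ is therefore zero, so it begins and ends on the same right circle. As $\pi_1\Sigma$ injects into the fundamental group of the cover, $\gamma$ is homotopic into that circle. ∎

**Proposition 3.3.** *If $K$ contains a staircase, then $A(K)$ contains a surface group.*

*Proof.* We may assume that every vertex of $K$ belongs to the staircase.

*Boundary words.* For every $i$ and every co-component $W$ of $X_i$, we choose $1\ne u_{i,W}\in A(W)$, and put $w_i=\prod_W u_{i,W}$. The choices are made by induction on $|W|$, for all $i$ at once.

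If $W=P_{i+1}$, then $U_1=W\cap X_{i+1}$ is a nonempty union of smaller co-components of $X_{i+1}$. So the coordinate $\xi_1\neq 1$ of $w_{i+1}$ in $A(U_1)$ has already been chosen. Likewise, if $W=Q_i$, we have $U_2=W\cap X_{i-1}$ and the coordinate $\xi_2$ of $w_{i-1}$ in $A(U_2)$.

Choose $u_{i,W}$ by Lemma 3.2 for these data, repeating a pair if only one case occurs. If neither occurs, choose any nontrivial element.

*Blocks.* Let $Y_i=(X_{i-1}\cup X_i)\setminus(P_i\cup Q_i)$. We map a block $\Sigma_i$ to
$$\mathcal S(X_{i-1}\cup X_i)=\mathcal S(P_i)\times\mathcal S(Q_i)\times\mathcal S(Y_i)$$
so that the left circles read $w_{i-1}$ and the right circles read $w_i$.

Lemma 3.2 gives a first coordinate that is right $(P_i\cap X_i)$-acylindrical. With left and right exchanged, it gives a second coordinate that is left $(Q_i\cap X_{i-1})$-acylindrical.

For the third coordinate we need any map with prescribed boundary values $y,y,y',y'$. Use the presentation
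$$\pi_1\Sigma_i=\langle l_1,l_2,r_1,r_2,e_1,\dots,e_6\mid l_1l_2r_1r_2e_1^2\cdots e_6^2\rangle,$$
where $l_1,l_2,r_1,r_2$ are the boundary loops. Send $e_1$ to $y'^{-1}$, $e_2$ to $y^{-1}$, and the other $e_j$ to $1$.

The product map is left $X_{i-1}$-acylindrical and right $X_i$-acylindrical.

*The closed surface.* Glue the right circles of $\Sigma_i$ to the left circles of $\Sigma_{i+1}$. Take two copies of the resulting surface. Join corresponding left boundary circles by annuli whose transverse arcs read $s$. This is possible because $s$ commutes with $w_0$. Do the same on the right with $t$. We obtain a closed connected surface $S$ with $\chi(S)=-16m$ and a map $S\to\mathcal S(K)$.

By conditions 1 and 3 of the definition, $A(K)$ is the fundamental group of a graph of groups. The vertex groups $A(X_{i-1}\cup X_i)$ are arranged in a path and amalgamated over the groups $A(X_i)$. There are also two loops, with stable letters $s$ and $t$ centralizing $A(X_0)$ and $A(X_m)$ respectively.

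Base $S$ at a left marked point of $\Sigma_1$. Represent a nontrivial element of $\pi_1S$ by paths between marked points in blocks, separated by as few crossings of gluing circles and annuli as possible.

If there is no crossing, its image is nontrivial by left acylindricity and $w_0\ne1$. Otherwise, by minimality, a subpath that enters and leaves a block on the same side is not homotopic into the boundary. By acylindricity it reads an element outside the corresponding edge group. The image is therefore a reduced word in the graph of groups, and is nontrivial [Se, I.5.2]. ∎

## 4. Non-free subgroups give staircases

**Theorem 4.1.** *Suppose $K$ has no detour and no tight staircase. Then every finitely generated subgroup of $A(K)$ that does not contain $\mathbb Z^2$ is free.*

We argue by contradiction throughout this section. By Grushko's theorem, $A(K)$ has a finitely generated, freely indecomposable, non-cyclic subgroup $H$ containing no $\mathbb Z^2$. Choose $K_0\subseteq K$ minimal such that $A(K_0)$ contains such an $H$.

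Then $|K_0|\ge2$, and $K_0$ is co-connected. Indeed, a subgroup of a direct product of two torsion-free groups either contains $\mathbb Z^2$ or injects into a factor.

Free indecomposability gives the following fact.

**(T)** If $H$ acts on a tree without inversions, with one orbit of edges and trivial edge stabilizers, then $H$ fixes a vertex. All other vertices have trivial stabilizer.

### 4.1 Fat sets and used vertices

Since $H$ is finitely generated, the hyperplanes that separate two points of a given $H$-orbit fall into finitely many $H$-orbits. Choose an orbit in $A(K_0)$ minimizing this number, and let $C\subseteq A(K_0)$ be the vertex set of its convex hull. Minimality gives:

**(M)** Every hyperplane crossing $C$ separates two points of every $H$-orbit in $C$.

By the choice of $K_0$, the labels of the edges of $C$ are exactly the vertices of $K_0$.

Base points $x,y$ will always lie in $C$. A vertex $v$ of $K$ is *used at $x$* if $C$ contains $xv$ or $xv^{-1}$. It is *used in $xA(U)$* if it is used at some point of $C\cap xA(U)$. A set is used if one of its vertices is.

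A set $X\subseteq K$ is *fat at $x$* if $x^{-1}Hx\cap A(X)\ne1$. A co-component $W$ of a fat set $X$ is *essential* if $X\setminus W$ is not fat at $x$. Let $J_x(X)$ be the union of the essential co-components. Both the fatness of $X$ and the set $J_x(X)$ depend only on the coset $xA(X)$.

**Lemma 4.2.** *Let $X\subseteq\Pi$, with $X$ fat at $x$.*

*(a) $J_x(X)$ is the smallest fat union of co-components of $X$.*

*(b) Every essential co-component $W$ of $\Pi$ contains an essential co-component of $X$. In particular, $W\subseteq X$ implies $W\subseteq J_x(X)$.*

*(c) If $J_x(\Pi)\subseteq X$, or if $\Pi\subseteq J_x(X)\cup J_x(X)^\perp$, then $J_x(X)=J_x(\Pi)$.*

*Proof.* Let $U,V$ be fat unions of co-components of $X$. Take nontrivial $g\in A(U)$ and $h\in A(V)$, both in $x^{-1}Hx$. Both $[g,h]$ and $\langle g\rangle\cap\langle h\rangle$ lie in $A(U\cap V)$. If $U\cap V$ were not fat, then $g,h$ would generate $\mathbb Z^2$. So fat unions are closed under intersection, which proves (a).

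For (b), the fat set $J_x(X)$ cannot lie in $\Pi\setminus W$, and a co-component of $X$ meeting $W$ lies in $W$.

In each case of (c), one of the two sets $J_x(X),J_x(\Pi)$ is a minimal fat union of co-components of both $X$ and $\Pi$. Apply (a). ∎

**Lemma 4.3.** *(a) If $v$ is used at $x$, then $N(v)$ is fat at $x$.*

*(b) If $F$ is fat at $x$ and $F\cap\Pi$ is not, then $F\setminus\Pi$ is used in $xA(\Pi)$.*

*(c) Let $\Pi$ be fat at $x$, and let $E$ be a component of $K\setminus\Pi$ used at $y\in xA(\Pi)$. Then $N(E)$ is fat at $y$.*

*Proof.* (a) Consider the hyperplane dual to a $v$-edge of $C$ at $x$. Its $H$-translates are disjoint and cut $C$ into pieces, with a dual tree. If $N(v)$ is not fat, then by (T) one piece is $H$-invariant. This contradicts (M).

(b) Take $1\neq h\in H$ with $x^{-1}hx\in A(F)$. A geodesic from $x$ to $hx$ lies in $C$ and has labels in $F$, not all in $\Pi$. Take its first label outside $\Pi$.

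(c) The set $\Pi$ is fat at $y$. Conjugating, assume $y=1$. Consider the Bass–Serre tree of
$$A(K)=A(N[E])*_{A(N(E))}A(K\setminus E),$$
with its edge $e=A(N(E))$ and vertex $o=A(K\setminus E)$. The $H$-stabilizer of $o$ is nontrivial, since $\Pi$ is fat.

By (M), some $h\in H$ has a reduced word beginning with a letter from $E$. Cut this word greedily into subwords with letters alternately in $N[E]$ and in $K\setminus E$. Each subword is reduced and contains a letter outside $N(E)$. Hence the geodesic from $o$ to $ho$ starts with $e$.

Collapse all edges outside $He$. The images of $o$ and $ho$ are distinct and have nontrivial stabilizers. By (T), the $H$-stabilizer of $e$ is nontrivial. ∎

### 4.2 Construction of caps

**Proposition 4.4.** *Let $D$ be a connected set used at $x$. Suppose $X=N(D)$ is fat at $x$, and put $L=J_x(X)$. Suppose $L$ is covered by a connected set $T$ anticomplete to $D$. Then $(D,L)$ has a cap.*

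*Proof.* We use induction on $|D|$, for all base points at once. We may assume that no vertex of $D$ is complete to $L$. The words *fat* and *essential*, and the symbol $J$, refer to $x$ unless stated otherwise.

Consider sets $\Pi$ with $X\subseteq\Pi\subseteq N[D]$. A *branch* of $\Pi$ is a component of $D\setminus\Pi$ that is used in $xA(\Pi)$. It is also a component of $K\setminus\Pi$, so Lemma 4.3(c) applies to it. A branch is *full* if it covers $J(\Pi)$.

We will enlarge $X$ to a set $\Pi$ with no full branch, and then find two marked sets in step.

**Step 1. If $E$ is a full branch of $\Pi$ and $N(E)\ne\Pi$, then $E$ has a vertex complete to $J(\Pi)$.**

Let $E$ be used at $y\in xA(\Pi)$. By Lemma 4.2(c), $J_y(N(E))=J(\Pi)$. Any $z\in\Pi\setminus N(E)$ lies outside $J(\Pi)$, so it is complete to $J(\Pi)$. Also $E\ne D$, since otherwise $\Pi=X=N(E)$.

By induction, with $\{z\}$ in the role of $T$, the pair $(E,J(\Pi))$ has a cap. By Lemma 2.3(b), this cap has length zero. Its tip is the required vertex.

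**Step 2. Choice of $\Pi$.**

Call $\Pi$ *admissible* if each of its essential co-components $W$ satisfies at least one of the following:

- (α) $W\subseteq X$;
- (β) $W^\perp\cap N[D]$ is fat;
- (γ) $W$ is covered by a branch of $\Pi$ that is not full.

The set $X$ is admissible. Fix a maximal admissible $\Pi$. Its inessential co-components all satisfy (β).

**Step 3. The set $\Pi$ has no full branch.**

Suppose $E$ is a full branch. We first prove:

> (1) If $\Pi\subsetneq\Pi^+\subseteq\Pi\cup E$, then some essential co-component of $\Pi^+$ that meets $E$ satisfies neither (β) nor (γ) for $\Pi^+$.

By maximality, it suffices to check the admissibility condition for an essential co-component $W$ of $\Pi^+$ that misses $E$. Such a $W$ is an essential co-component of $\Pi$. Conditions (α) and (β) are unchanged.

Suppose $W$ is covered by a non-full branch $E_0$ of $\Pi$. Then $E_0$ is anticomplete to $E$ and is a branch of $\Pi^+$. If $J(\Pi^+)$ meets $E$, then $E_0$ does not cover it. Otherwise $J(\Pi^+)=J(\Pi)$ by Lemma 4.2(c), and again $E_0$ does not cover it. So (γ) persists, which proves (1).

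For $e\in E$, let $M(e)$ be the co-component of $\Pi\cup\{e\}$ containing $e$. Applying (1) to $\Pi\cup\{e\}$ gives:

> (2) For every $e\in E$, the set $M(e)^\perp\cap N[D]$ is not fat.

If $e$ were complete to $J(\Pi)$, we would have $J(\Pi)\subseteq M(e)^\perp$, contrary to (2). So no vertex of $E$ is complete to $J(\Pi)$. By Step 1, $N(E)=\Pi$.

Next we show:

> (3) A connected subset of $E$ that covers a co-component $W$ of $\Pi$ contains a vertex complete to $W$.

In case (α), we may assume $W$ is essential, since otherwise (β) holds. Then $W\subseteq L$ by Lemma 4.2(b), and Lemma 2.2(ii) applies with $T$. In case (γ), Lemma 2.2(ii) applies with the non-full branch.

In case (β), suppose $e\in E$ is complete to $W^\perp$. Then $M(e)\subseteq W\cup\{e\}$, so $W^\perp\subseteq M(e)^\perp$, contrary to (2). Thus Lemma 2.2(i) applies. This proves (3).

Choose $d\in E$ used in $xA(\Pi)$. The set $\{d\}$ does not cover $\Pi$, but $E$ does. Let $E'$ be a maximal connected subset of $E$ that contains $d$ and does not cover $\Pi$. Put
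$$B=N(E')\cap E\ne\emptyset,\qquad \Pi^+=\Pi\cup B.$$
Let $Y$ be the union of the co-components of $\Pi$ not covered by $E'$. For $b\in B$, the set $E'\cup\{b\}$ covers $\Pi$. So $b$ is complete to $Y$, by (3).

Now $E'$ is a branch of $\Pi^+$. It covers $\Pi^+\setminus Y$, which contains every co-component of $\Pi^+$ meeting $B$. By (1), $E'$ must be full. Since it does not cover $\Pi^+$, Step 1 gives a vertex $e\in E'$ complete to the fat set $F=J(\Pi^+)$.

Every vertex of $(\Pi\setminus F)\cup\{e\}$ is then complete to $F$. So $M(e)$ lies in this set, and $F\subseteq M(e)^\perp$. This contradicts (2) and completes Step 3.

**Step 4. Two marked sets in step.**

We have $\Pi\ne X$, since otherwise $D$ would be a full branch. The set $D$ does not cover $J(\Pi)$. Otherwise Lemma 4.2(c) would give $J(\Pi)=L$, and any vertex of $\Pi\setminus X\subseteq D$ would be complete to $L$.

Let $\mathcal E$ consist of $D$ and the branches of $\Pi$. We have shown that no member of $\mathcal E$ covers all essential co-components of $\Pi$.

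On the other hand, each essential co-component $W$ is covered by some member. This is clear in cases (α) and (γ). In case (β), the set $F=W^\perp\cap N[D]$ is fat, while $F\cap\Pi=\Pi\setminus W$ is not. By Lemma 4.3(b), some branch meets $F$, and hence covers $W$.

Put $L_D=L$. For each branch $E$, choose $y\in xA(\Pi)$ at which it is used, and put $L_E=J_y(N(E))$. By Lemma 4.2(b), for every $E\in\mathcal E$ the set $L_E$ meets every essential co-component of $\Pi$ and contains those that $E$ covers.

Choose $E_1\in\mathcal E$ covering as many essential co-components as possible. Let $Q$ be one it does not cover, and let $E_2\in\mathcal E$ cover $Q$. By the choice of $E_1$, some essential co-component $P$ is covered by $E_1$ but not by $E_2$. Hence $(E_1,L_{E_1})$ and $(E_2,L_{E_2})$ are in step.

Suppose $E_2$ is a branch, and choose $z\in P\setminus N(E_2)$. Put $T_2=E_1\cup\{z\}$ if $E_1$ is a branch, and $T_2=T\cup\{z\}$ if $E_1=D$. Then $T_2$ is connected and anticomplete to $E_2$. It covers $N(E_2)$, because $T_2-z$ covers $P$ and $z$ is complete to $\Pi\setminus P$. By induction, $(E_2,L_{E_2})$ has a cap. The same argument applies to $E_1$ if it is a branch.

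If both were branches, Lemma 2.3(a) would give a tight staircase. So one of them is $D$. Placing $(D,L)$ before the cap of the other gives a cap for $(D,L)$. ∎

### 4.3 Proof of Theorem 4.1

A *cut* is a pair $(x,X)$ such that $X$ is fat at $x$ and at least two components of $K\setminus X$ are used in $xA(X)$. For a set $\Pi$ that is fat at $x$, we have two observations.

> (4) If $K_0\not\subseteq\Pi$, then some component of $K\setminus\Pi$ is used in $xA(\Pi)$.

To see this, follow a path in $C$ from $x$ through an edge with label outside $\Pi$, and stop at the first such label.

> (5) Suppose a component $E$ of $K\setminus\Pi$ is used at $y\in xA(\Pi)$, and some $v\notin N[E]$ is used in $xA(\Pi)$. Then $(y,N(E))$ is a cut.

Fatness is Lemma 4.3(c). Follow a geodesic in $C\cap xA(\Pi)$ from $y$ to a point where $v$ is used, and then follow the $v$-edge. The first label outside $N(E)$ is not in $E$, and it is used in $yA(N(E))$. This proves (5).

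Cuts exist. Indeed, let $v$ be used at $x$. Then $N[v]$ is fat by Lemma 4.3(a), and $K_0\not\subseteq N[v]$ because $K_0$ is co-connected. Apply (4) and (5).

Choose a cut $(x,X)$ with the greatest number of essential co-components. Subject to this, minimize the size of $L=J_x(X)$, and then the size of $X$. Lemma 4.2(b) gives:

> (6) If $J_x(\Pi)=L$, and $(y,X')$ is a cut with $y\in xA(\Pi)$ and $X'\subseteq\Pi$, then $J_y(X')=L$.

Indeed, each co-component of $L$ contains an essential co-component of $X'$. By maximality there are no others. So $J_y(X')\subseteq L$, and equality follows from minimality.

Let $D,T$ be distinct components of $K\setminus X$ used in $xA(X)$. By (5), (6) and the minimality of $|X|$, we have $N(D)=N(T)=X$. Proposition 4.4, applied at points where $D$ and $T$ are used, gives caps for $(D,L)$ and $(T,L)$. By Lemma 2.3(b) and (c), both caps have length zero. So both $D$ and $T$ meet $L^\perp$.

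Put $\Pi=L\cup L^\perp$. It contains $X$, and $J_x(\Pi)=L$ by Lemma 4.2(c). The co-connected set $K_0$ meets both the fat set $L$ and the used set $D$, so it is not contained in $\Pi$. By (4), some component $E$ of $K\setminus\Pi$ is used at a point $y\in xA(\Pi)$.

The set $E$ lies in one component of $K\setminus X$. By symmetry we may assume that it is anticomplete to $T$. By (5) and (6), $J_y(N(E))=L$. Proposition 4.4 gives a cap for $(E,L)$. This cap has positive length, since $E$ misses $L^\perp$.

Lemma 2.3(b), with $z\in T\cap L^\perp$, now gives a tight staircase. This contradiction proves Theorem 4.1. ∎

**Proof of Theorem A.** Clearly (1) implies (2). Theorem 4.1 and Lemma 2.1(a) show that (2) implies (3). Finally, (3) implies (1) by [SDS] for long holes, by [K1] or [CSS] for the prism, and by Proposition 3.3 for staircases. ∎

## 5. The algorithm and the corollaries

**Lemma 5.1.** *In a staircase, each of $V_i^+\setminus X_i$ and $V_i^-\setminus X_i$ contains a connected set covering $X_i$. These sets can be chosen to contain $t$ and $s$ respectively.*

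*Proof.* Put $U_m=\{t\}$ and $U_{i-1}=U_i\cup(Q_i\setminus X_{i-1})$. Then $U_i\subseteq V_i^+\setminus X_i$.

Suppose $U_i$ is connected and covers $X_i$. Since $Q_i\subseteq X_i$, the set $U_{i-1}$ is connected. Every vertex of $X_{i-1}\setminus X_i$ is complete to $Q_i$, so $U_{i-1}$ covers $X_{i-1}$. Downward induction proves the claim for $V_i^+$, and reversal gives it for $V_i^-$. ∎

A *minimal separator* is a set $X$ such that at least two components of $K\setminus X$ cover $X$. Call these components *sides*. We use two published facts.

- An $n$-vertex graph without long holes or long antiholes has $O(n^2)$ minimal separators [BT].
- The minimal separators of an $n$-vertex graph can be listed in time $O(n^3)$ per separator [BBC].

**Proof of Theorem B.** First test for a detour. For all $z,z'$ and all distinct non-adjacent $p,q\in\{z,z'\}^\perp$, look for a path from $p$ to $q$ whose interior avoids $\{z,z'\}^\perp\cup\{p,q\}^\perp$. A shortest such path gives a detour, and every detour is detected. If one exists, answer yes, by Lemma 2.1(a).

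Otherwise, by Lemma 2.1(b), we can list all sides in polynomial time. Form a directed graph on them, with an arc $D\to D'$ when $D'\subseteq D$ and $(N(D),N(D'))$ is a step.

Call $D$ *terminal* if there are $b,t\in D$ such that
$$\big(N(D),\ N(t)\cap(N(D)\cup\{b\})\big)$$
is a step. Call $D$ *initial* if this holds for some $b,t\notin N[D]$. Answer yes exactly when there is a directed path, possibly of length zero, from an initial side to a terminal side.

Such a path gives a staircase. List the neighbourhoods of its sides and add the two end steps. Condition 3 holds as in the proof of Lemma 2.3.

Conversely, suppose $A(K)$ contains a surface group. By Theorem 4.1 there is a tight staircase, and $m\ge2$ by Lemma 2.1(b). For $0<i<m$, let $D_i$ be the component of $K\setminus X_i$ containing $t$. By tightness and Lemma 5.1, $D_i$ is a side, $N(D_i)=X_i$, and $D_i$ misses $V_i^-$. Hence $D_1\to\dots\to D_{m-1}$ is a directed path.

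Choose $b\in Q_m\setminus X_{m-1}$ with a non-neighbour in $Q_m\cap X_{m-1}$. Then $b,t$ show that $D_{m-1}$ is terminal. The required co-components of $X_{m-1}\cup\{b\}$ are $P_m$ and the one containing $b$. The same argument at the other end shows that $D_1$ is initial. ∎

**Proof of Corollary C.** (a) Let $K_1,K_2$ be glued along the clique $M$. No clique separates a hole or a prism, so it suffices to consider a staircase in the union.

In the sequence $P_1,Q_1,\dots,P_m,Q_m$, no term lies in $M$. Each $P_i$ is complete to $Q_i$. The sets $Q_i$ and $P_{i+1}$ are co-components of $X_i$, so they are equal or complete to each other.

Every neighbour of a vertex in $K_j\setminus M$ lies in $K_j$. Hence all these terms lie in the same $K_j$, and so do $s$ and $t$. Intersecting every $X_i$ with $K_j$ gives a staircase in $K_j$.

(b) An obstruction that does not contain both $a$ and $a'$ has a copy in $K-a'$. A long hole or a prism cannot contain both.

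Suppose a staircase contains both. By Lemma 5.1, a vertex of $X_i$ has neighbours on both sides of $X_i$. So $a$ and $a'$ belong to exactly the same sets $X_i$. They are not the two ends, since $Q_m\setminus X_{m-1}$ contains a neighbour of $t$ that is not adjacent to $s$.

Any $P_i$ or $Q_i$ containing $a'$ also contains $a$, and it remains co-connected and split when $a'$ is deleted. Thus deleting $a'$ leaves a staircase. ∎

**Proof of Corollary D.** The graph $Z_n$ is a staircase, so it is not surface-free. We show that $Z_n-t$ is surface-free.

Suppose it has a long hole, and let $c_j$ have the largest index on the hole. Then $j\ge4$, and the neighbours of $c_j$ on the hole are $c_{j-1}$ and $c_{j-3}$. The other neighbour of $c_{j-1}$ is $c_{j-2}$, $c_{j-4}$ or $s$. In each case it is adjacent to $c_{j-3}$, a contradiction.

The only triangles are $sc_1c_2$ and $sc_2c_3$, so there is no prism. The ends of a staircase are distinct and non-adjacent, and each lies in at least two triangles. So there is no staircase either. Thus $Z_n-t$ is surface-free, and by symmetry so is $Z_n-s$.

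Finally, each $c_j$ is an end of some three-vertex path $X_i$. So $Z_n-c_j$ is obtained by gluing induced subgraphs of $Z_n-t$ and $Z_n-s$ along the edge $X_i-c_j$. It is surface-free by Corollary C(a). ∎
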